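# From big Ramsey degrees to big Ramsey structures and completion flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every ω-categorical structure with finite big Ramsey degrees admits a big Ramsey structure. The same holds for every Fraïssé structure with Roelcke precompact automorphism group, which answers a question of Zucker for these structures. The proof rests on a compactness theorem for colourings and also works for metric structures. There, compact big Ramsey degrees yield big Ramsey colourings and a unique, metrizable universal completion flow. This applies to the isometry group of the Urysohn sphere. Finally, we answer a second question of Zucker in the negative by exhibiting an oligomorphic group with no universal completion flow.

## 1. Introduction

### Three problems

Let $\mathbf F$ be a countable relational structure and $A$ a finite substructure. The *big Ramsey degree* $\mathrm{BRD}(A)$ is the least $t$ such that every finite colouring of $\mathrm{Emb}(A,\mathbf F)$ takes at most $t$ values inside some copy of $\mathbf F$.

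An expansion $\mathbf F^*$ of $\mathbf F$ colours each $e\in\mathrm{Emb}(A,\mathbf F)$ by the pullback of $\mathbf F^*$ along $e$. It is a *big Ramsey structure* if, for every $A$, this colouring has exactly $\mathrm{BRD}(A)<\infty$ colours and all of them occur in every copy of $\mathbf F$. An expansion is *recurrent* if it embeds into its restriction to every copy of $\mathbf F$.

A *flow* of a topological group $G$ is a compact Hausdorff space $Y$ with a continuous right action. The action extends continuously to the left completion $\widehat G$. A point $y$ is a *completion point* if $y\eta$ has dense orbit for every $\eta\in\widehat G$, and $Y$ is then a *completion flow*. It is *universal* if it maps equivariantly onto every completion flow.

Addressing Problem 11.2 of Kechris, Pestov and Todorcevic [11], Zucker [18] proved that if a Fraïssé structure admits a big Ramsey structure, then its automorphism group has a unique universal completion flow. He left two questions open.

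**Problem 1.** Does a Fraïssé structure with finite big Ramsey degrees admit a big Ramsey structure?

Hubička and Zucker call this question "wide open" [10, Question 3.6]. Big Ramsey structures have been obtained from exact computations of the degrees, as in [6, 12, 2]. The best general results are the transfer theorems of Hubička–Zucker [10] and Hu [8, Theorem 1.1]. Both start from an auxiliary expansion that already satisfies an infinite Ramsey theorem.

**Problem 2.** Does every topological group have a unique universal completion flow?

The existence question is raised again in [3].

Bice, de Rancourt, Hubička and Konečný [4] extended big Ramsey degrees to a monoid $M$ acting by isometric embeddings on a metric space $X$. A *colouring* is now a 1-Lipschitz map from $X$ to a compactum, that is, a compact metric space. We write composition as juxtaposition, and $d_\infty$ for the uniform distance.

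- A compactum $K$ is *universal* if for every colouring $\psi:X\to L$ and $\varepsilon>0$ there are $q\in M$, a colouring $\chi:X\to K$ and a 1-Lipschitz $\varphi:K\to L$ with $d_\infty(\psi q,\varphi\chi q)\le\varepsilon$.
- A colouring $\chi:X\to K$ is a *big Ramsey colouring* if, for every $p\in M$, the set $\chi(pX)$ is dense in $K$, and for all $\psi$ and $\varepsilon$ there are $q$ and $\varphi$ as above with $d_\infty(\psi pq,\varphi\chi pq)\le\varepsilon$.

**Problem 3** ([4]). Does the existence of universal compacta imply the existence of big Ramsey colourings? Does Zucker's correspondence extend to metric structures?

### Results

A closed group $G$ of permutations of a countable set is *Roelcke precompact* if each open subgroup has finitely many double cosets in $G$. This holds for the automorphism group of every ω-categorical structure, and so for every Fraïssé structure in a finite relational language.

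**Theorem A.** *Let $\mathbf F$ be a countable relational structure which is ω-categorical, or is a Fraïssé structure with Roelcke precompact automorphism group. If $\mathbf F$ has finite big Ramsey degrees, then it admits a big Ramsey structure. In the Fraïssé case this can be chosen so that every expansion of $\mathbf F$ by finitely many of its relations is recurrent.*

Call an action $M\curvearrowright X$ *homogeneous* if $X$ is a bounded, complete, separable metric space and $M$ is the pointwise closure in $X^X$ of a group $G$ of surjective isometries. Finite products carry the maximum metric, and powers of $X$ carry the diagonal action. Let $\mathrm{pk}_\varepsilon(S)$ be the largest size of a subset of $S$ whose pairwise distances exceed $\varepsilon$. Our Ramsey hypothesis is:

> **(F)** For every $\varepsilon>0$ there is $t$ such that every colouring $f$ admits $\eta\in M$ with $\mathrm{pk}_\varepsilon f(\eta X)\le t$.

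If $K$ is a universal compactum, then (F) holds with $t=\mathrm{pk}_{\varepsilon/2}(K)$.

**Theorem B.** *Let $M\curvearrowright X$ be homogeneous and suppose that $X^2$ satisfies (F). Then there is a colouring $\chi:X\to K$ with dense range and the following property.*

> **(R)** *For every colouring $\psi:X\to L$ and every $p\in M$ there is a 1-Lipschitz $\varphi:K\to L$ such that, for every $\varepsilon>0$, some $q\in M$ satisfies*
> $$d_\infty(\chi pq,\chi)\le\varepsilon\quad\text{and}\quad d_\infty(\psi pq,\varphi\chi)\le\varepsilon .$$

*In particular, $\chi$ is a big Ramsey colouring.*

Thus, for homogeneous actions, the four conditions compared in [4, Proposition 2.6] are equivalent when each is required of all powers $X^n$.

**Theorem C.** *Let $X$ be a bounded, complete, separable metric space and $G\le\mathrm{Iso}(X)$ a closed subgroup. Suppose that every $X^n$ satisfies (F) for the pointwise closure of $G$. Then $G$ has a universal completion flow, which is metrizable and unique up to isomorphism. Its underlying space is the target of a big Ramsey colouring for $\widehat G\curvearrowright\widehat G$. This applies to the isometry group of the Urysohn sphere.*

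**Theorem D.** *Let $V$ be the vector space of countably infinite dimension over $\mathbb F_2$. The Polish group $\mathrm{GL}(V)$ has two metrizable completion flows such that no completion flow maps onto both. In particular, it has no universal completion flow.*

Two cases are not settled here. The first is Problem 1 without Roelcke precompactness, where I know of no Fraïssé structure with finite big Ramsey degrees. The second is the implication in Problem 3 for arbitrary monoids, or in one fixed arity.

The difficulty in Problem 1 is that each Ramsey step passes to a smaller copy, and infinitely many steps may leave nothing. We first show that a Ramsey step can be made by an embedding close to the identity, at a bounded cost in colours (§3). Infinite products of such steps converge. Iterated ultrafilters then make the limit independent of the starting colouring (§4).

## 2. Preliminaries

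Let $M\curvearrowright X$ be homogeneous. Fix a dense sequence $(x_i)_{i\ge1}$ in $X$ and put
$$\partial(\eta,\theta)=\sum_i2^{-i}d(\eta x_i,\theta x_i),\qquad |\eta|=\partial(\eta,1).$$
This is a bounded, complete, separable metric on $M$ inducing pointwise convergence, and $\partial(\xi\eta,\xi\theta)=\partial(\eta,\theta)$. Hence $(M,\partial)$ is the left completion of $G$. The action of $M$ on $(M,\partial)$ by left multiplication is again homogeneous.

We have $|\eta\theta|\le|\eta|+|\theta|$. If $\sum|\eta_k|<\infty$, then the infinite product $\theta=\eta_0\eta_1\cdots$ converges. It satisfies $|\theta|\le\sum|\eta_k|$, and $\theta\in\eta_0\cdots\eta_kM$ for every $k$.

For compacta, write $K\le L$ if there is a 1-Lipschitz surjection $L\to K$. We use three standard facts.

1. A 1-Lipschitz surjection of a compactum onto itself is an isometry [5, §1.6].
2. A sequence of compacta $K_n$ with bounded diameters, and with $\sup_n\mathrm{pk}_\varepsilon K_n<\infty$ for all $\varepsilon$, embeds isometrically in a single compactum [7, §6].
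3. The Gromov–Hausdorff space of compacta is separable, and $\le$ is a closed relation on it.

For closedness in Fact 3, use Fact 2 and take a Hausdorff-convergent subsequence of the graphs of the surjections.

## 3. Ramsey steps near the identity

In §§3–5 the action is homogeneous and $X^2$ satisfies (F).

**Lemma 1.** *For all $r,\varepsilon>0$ there is $t$ such that every colouring $f$ of $X$ admits $\eta\in M$ with $|\eta|<r$ and $\mathrm{pk}_\varepsilon f(\eta X)\le t$.*

The proof colours a pair by the first of a rapidly growing sequence of colourings that separates it. This is in the spirit of the lower bounds in [9].

*Proof.* Suppose the statement fails for $r,\varepsilon$. Composing a counterexample with $s^{-1}$, we get for each $s\in G$ and each $t$ a colouring $f$ such that
$$\mathrm{pk}_\varepsilon f(\eta X)>t\quad\text{whenever }\partial(\eta,s)<r.\tag{1}$$

Fix $m\ge1$. Let $(s_j,k_j)_{j\ge0}$ enumerate $G_0\times\{1,\dots,m\}$, where $G_0\subseteq G$ is countable and dense. Choose colourings $f_j:X\to L_j$ recursively. Partition $\prod_{i<j}L_i$ into finitely many sets of diameter at most $\varepsilon/2$, say $t_j$ of them. Then let $f_j$ satisfy (1) for $s_j$ and $t_j$. Put
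$$Q_j=\{(x,y): d(f_ix,f_iy)\le\varepsilon/2\text{ for all }i<j,\ \ d(f_jx,f_jy)>\varepsilon\}.$$

If $\partial(\eta,s_j)<r$, the pigeonhole principle shows that $(\eta X)^2$ meets $Q_j$. The functions $(x,y)\mapsto d(f_ix,f_iy)$ are 2-Lipschitz, so distinct sets $Q_i,Q_j$ are at distance at least $\varepsilon/4$.

Let $P_k=\bigcup\{Q_j:k_j=k\}$. These $m$ sets are pairwise at distance at least $\varepsilon/4$, and every $(\eta X)^2$ meets all of them. The colouring
$$w\mapsto\big(\min\{d(w,P_k),\varepsilon/4\}\big)_{k\le m}$$
of $X^2$ therefore takes $m$ values at pairwise distance $\varepsilon/4$ on every $(\eta X)^2$. Since $m$ was arbitrary, this contradicts (F). ∎

**Lemma 2.** *For every $r>0$ there is a function $T_r:(0,\infty)\to\mathbb N$ such that every colouring $f$ of $X$ admits $\eta$ with $|\eta|\le r$ and $\mathrm{pk}_\varepsilon f(\eta X)\le T_r(\varepsilon)$ for all $\varepsilon>0$.*

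*Proof.* For $j=0,1,\dots$ obtain $\eta_j$ by applying Lemma 1 to $f\eta_0\cdots\eta_{j-1}$, with parameters $r2^{-j-1}$ and $2^{-j}$. Take $\eta=\eta_0\eta_1\cdots$. ∎

Fix a compactum $L$, and let $\mathcal L$ be the set of colourings $X\to L$. It is compact and metrizable under pointwise convergence.

**Lemma 3.** *For every $r>0$ there is a totally bounded pseudometric $\rho$ on $\mathcal L$ with the following property. For every finite $S\subseteq\mathcal L$ and $\delta>0$, some $\eta$ with $|\eta|\le r$ satisfies*
$$d_\infty(f\eta,g\eta)\le\rho(f,g)+\delta\qquad(f,g\in S).$$

*Proof.* For finite $S$, apply Lemma 2 to the joint colouring $X\to L^S$ to obtain $\eta_S$. Put $\rho_S(f,g)=d_\infty(f\eta_S,g\eta_S)$.

Given $\varepsilon$, there is a set $Y\subseteq\eta_SX$ of at most $T_r(\varepsilon)$ points whose joint colours are $\varepsilon$-dense among the joint colours of $\eta_SX$. Thus
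$$\rho_S(f,g)\le2\varepsilon+\max_{y\in Y}d(fy,gy)\qquad(f,g\in S).$$
If $L$ is covered by $n(\varepsilon)$ sets of diameter at most $\varepsilon$, this gives
$$\mathrm{pk}_{3\varepsilon}(S,\rho_S)\le n(\varepsilon)^{T_r(\varepsilon)}.$$

Take an ultrafilter on the finite subsets of $\mathcal L$ that contains every set $\{S:S\supseteq S_0\}$. Let $\rho$ be the pointwise limit of $\rho_S$ along it. The packing bound does not depend on $S$, so it passes to $(\mathcal L,\rho)$. The required $\eta$ is $\eta_{S'}$ for a suitable $S'\supseteq S$. ∎

## 4. A compactness theorem for colourings

For $f,z\in\mathcal L$ put
$$D(f,z)=\inf_{\eta\in M}d_\infty(f\eta,z).$$
This function need not be symmetric, but it satisfies $D(f,h)\le D(f,g)+D(g,h)$.

**Theorem 4.** *For every ultrafilter $\mathcal U$ on $\mathcal L$ there is $z\in\mathcal L$ with $\lim_{f\to\mathcal U}D(f,z)=0$.*

When $X$ and $L$ carry the discrete metric, this is a finite basis theorem: there are finitely many colourings such that every colouring contains a copy of one of them.

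*Proof.* Put $D_k(f,h)=\inf\{d_\infty(f\eta,h):|\eta|\le2^{-k}\}$. We construct ultrafilters $\mathcal U_0=\mathcal U,\mathcal U_1,\dots$ on $\mathcal L$ such that
$$\lim_{f\to\mathcal U_k}e_k(f)=0,\quad\text{where}\quad e_k(f)=\lim_{h\to\mathcal U_{k+1}}D_k(f,h).\tag{2}$$

Given $\mathcal U_k$, take $\rho$ from Lemma 3 with $r=2^{-k}$, and set $a(f)=\lim_{g\to\mathcal U_k}\rho(f,g)$. By total boundedness, $\mathcal U_k$ contains sets of arbitrarily small $\rho$-diameter. Hence $\lim_{f\to\mathcal U_k}a(f)=0$.

The sets
$$\{h:D_k(f,h)\le a(f)+\delta\}\qquad(f\in\mathcal L,\ \delta>0)$$
have the finite intersection property. Indeed, given a finite $S$ and $\delta$, choose $g$ with $\rho(f,g)\le a(f)+\delta/2$ for all $f\in S$. Apply Lemma 3 to $S\cup\{g\}$ and $\delta/2$, and take $h=g\eta$. Let $\mathcal U_{k+1}$ contain all these sets. Then $e_k\le a$, which proves (2).

Let $z_k$ be the pointwise limit of $\mathcal U_k$. Let $z$ be the pointwise limit of some subsequence of $(z_k)$. We show that $z$ works.

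Fix $\varepsilon>0$ and put $\varepsilon_k=\varepsilon2^{-k-1}$. The set
$$B_k=\{f:e_k(f)<\varepsilon_k,\ \ d(fx_i,z_kx_i)<2^{-k}\text{ for }i\le k\}$$
belongs to $\mathcal U_k$. Take any $f_0\in B_0$. Given $f_k\in B_k$, the set $\{h:D_k(f_k,h)<\varepsilon_k\}$ belongs to $\mathcal U_{k+1}$, so it meets $B_{k+1}$. We can therefore choose $f_{k+1}\in B_{k+1}$ and $\eta_k$ with
$$|\eta_k|\le2^{-k},\qquad d_\infty(f_k\eta_k,f_{k+1})<\varepsilon_k .$$

By induction, $d_\infty(f_0\eta_0\cdots\eta_{k-1},f_k)<\varepsilon$ for all $k$. The first argument converges pointwise to $f_0\theta$, where $\theta=\eta_0\eta_1\cdots$. Along the chosen subsequence, $f_k$ converges to $z$ at every $x_i$. Hence $d_\infty(f_0\theta,z)\le\varepsilon$. We have shown that $D(\cdot,z)\le\varepsilon$ on $B_0\in\mathcal U$. ∎

## 5. Proof of Theorem B

Write $z\preceq f$ if $D(f,z)=0$. This is a preorder on the colourings with a given target. Call $z$ *recurrent* if $z\preceq z\eta$ for all $\eta\in M$. Let $R(f)$ be the closure of $f(X)$.

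**Step 1: below every colouring $f$ there is a recurrent one.** Let $\mathcal C$ be a nonempty $\preceq$-chain. Apply Theorem 4 to an ultrafilter containing the sets $\{g\in\mathcal C:g\preceq h\}$ for $h\in\mathcal C$. Since $D(h,z)\le D(g,z)$ whenever $g\preceq h$, the resulting $z$ is a lower bound for $\mathcal C$.

By Zorn's lemma there is a minimal $z\preceq f$. As $z\eta\preceq z$ for all $\eta$, minimality makes $z$ recurrent.

**Step 2: if $z$ is recurrent, then for every $g$ with the same target,**
$$D(g,z)\le D(z,g)\quad\text{and}\quad d_H(R(z),R(g))\le D(z,g).\tag{3}$$
Here $d_H$ is the Hausdorff distance. For every $\eta$ we have
$$D(g,z)\le d_\infty(g,z\eta)+D(z\eta,z)=d_\infty(g,z\eta),$$
which gives the first inequality. The second follows because, for all $f$ and $h$, each point of $R(h)$ lies within $D(f,h)$ of $R(f)$.

**Step 3: the class $\mathcal R=\{R(z):z\text{ recurrent}\}$ has a $\le$-greatest element.** The class is upward directed. Given recurrent $z_1,z_2$, take a recurrent $(z_1',z_2')\preceq(z_1,z_2)$. Its closed range projects onto $R(z_i')$, which equals $R(z_i)$ by (3).

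For recurrent $z$, (3) also gives $R(z\eta)=R(z)$. So Lemma 2 yields $\mathrm{pk}_\varepsilon R(z)\le T_1(\varepsilon)$. The diameter of $R(z)$ is at most that of $X$.

Choose a Gromov–Hausdorff dense sequence $(K_n)$ in $\mathcal R$, and recurrent colourings $z_n$ with $R(z_n)\ge K_1,\dots,K_n$. By Fact 2 we may assume that the $z_n$ have a common target. Theorem 4 gives $\chi$ such that $D(z_n,\chi)\to0$ along a nonprincipal ultrafilter on $\mathbb N$. By Step 1 and the triangle inequality, we may take $\chi$ recurrent.

Put $K=R(\chi)$. By (3), a subsequence of $R(z_n)$ converges to $K$. By Fact 3, $K\ge K_n$ for every $n$, and hence $K$ is greatest in $\mathcal R$.

**Step 4: $\chi:X\to K$ satisfies (R).** Given $\psi$ and $p$, choose a recurrent $(\chi',\psi')\preceq(\chi p,\psi p)$. Let $R\subseteq K\times L$ be its closed range. Since $\chi'\preceq\chi$, (3) gives $\chi\preceq\chi'$ and $R(\chi')=K$.

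The projection $R\to K$ is thus a 1-Lipschitz surjection, while $R\le K$ by Step 3. By Fact 1, the projection is an isometry. So $R$ is the graph of a 1-Lipschitz map $\varphi:K\to L$, and $\psi'=\varphi\chi'$. Therefore
$$(\chi,\varphi\chi)\preceq(\chi',\varphi\chi')\preceq(\chi p,\psi p),$$
which is (R).

The first inequality in (R) shows that $\chi(pX)$ is dense. The two inequalities together give $d_\infty(\psi pq,\varphi\chi pq)\le2\varepsilon$. So $\chi$ is a big Ramsey colouring. ∎

## 6. Proof of Theorem A

### The Fraïssé case

Give $\mathbf F=\{x_1,x_2,\dots\}$ the discrete metric, and let $G=\mathrm{Aut}(\mathbf F)$. Then $M=\mathrm{Emb}(\mathbf F,\mathbf F)$. Put $A_n=\{x_1,\dots,x_n\}$ and $H_n=\mathrm{Emb}(A_n,\mathbf F)$. The restriction map $M\to H_n$ is onto. Its fibres have diameter at most $2^{-n}$ and lie at distance at least $2^{-n}$ from each other.

We check that $M^2$ satisfies (F). By Roelcke precompactness, $G$ has finitely many orbits on $H_n^2$. Each is $M$-equivariantly a copy of some $\mathrm{Emb}(B,\mathbf F)$ with $B$ finite. Treating the orbits in turn gives a number $t_n$ such that every finite colouring of $H_n^2$ takes at most $t_n$ values on some $\eta H_n^2$.

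Given a colouring $f:M^2\to L$, partition $L$ into finitely many pieces of diameter at most $2^{-n}$. Colour each element of $H_n^2$ by the piece containing the $f$-value of a chosen point in its fibre. Then some $f(\eta M^2)$ is covered by $t_n$ sets of diameter at most $3\cdot2^{-n}$. This proves (F).

Let $\chi:M\to K$ be given by Theorem B. For finite $A\subseteq\mathbf F$, let $\mathcal B_A$ be the Boolean algebra of all $S\subseteq\mathrm{Emb}(A,\mathbf F)$ such that
$$\{\eta:\eta|_A\in S\}=\chi^{-1}(U)\quad\text{for some clopen }U\subseteq K.$$

**Claim.** *Let $p\in M$, let $\mathcal S$ be a finite family of members of these algebras, and let $c$ be a finite colouring of $\mathrm{Emb}(B,\mathbf F)$. There is $q\in M$ such that $pq$ preserves each $S\in\mathcal S$ and its complement, and the colour classes of $e\mapsto c(pqe)$ belong to $\mathcal B_B$.*

To prove this, choose $n$ with $B\subseteq A_n$, and put distinct colours at distance $2^{-n}$. Then $\psi(\eta)=c(\eta|_B)$ is 1-Lipschitz. Apply (R) with $\varepsilon$ smaller than $2^{-n}$ and smaller than $d(U,K\setminus U)$ for each clopen set $U$ associated with $\mathcal S$. The first inequality of (R) gives the preservation. The second gives $\psi pq=\varphi\chi$, and the fibres of $\varphi$ are clopen. This proves the claim.

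The claim has two consequences.

**(a)** *$\mathcal B_A$ is finite with exactly $\mathrm{BRD}(A)$ atoms, and each atom meets every copy of $\mathbf F$.* By preservation, every nonempty member of $\mathcal B_A$ meets every copy. So there are at most $\mathrm{BRD}(A)$ pairwise disjoint nonempty members. Conversely, by the claim, every finite colouring has a copy on which it takes no more values than there are atoms.

**(b)** *If $a:A\to B$ is an embedding and $S\in\mathcal B_A$, then $\{e\in\mathrm{Emb}(B,\mathbf F):ea\in S\}\in\mathcal B_B$.* Let $c$ be the indicator of this set, and apply the claim with $p=1$ and $\mathcal S=\{S\}$. Since $q$ preserves $S$ and its complement, $c(qe)=c(e)$ for all $e$.

Define $\mathbf F^*$ by adding the relation $\{e(\bar a):e\in S\}$ for every nonempty finite $A\subseteq\mathbf F$ and every $S\in\mathcal B_A$. Here $\bar a$ is a fixed enumeration of $A$.

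Two embeddings $e,e':B\to\mathbf F$ have the same pullback exactly when $ea\in S\Leftrightarrow e'a\in S$ for all $A$, all $a\in\mathrm{Emb}(A,B)$ and all $S\in\mathcal B_A$. By (b), and by taking $a=\mathrm{id}_B$, this happens exactly when $e$ and $e'$ lie in the same atom of $\mathcal B_B$. By (a), $\mathbf F^*$ is a big Ramsey structure. The recurrence assertion is the preservation part of the claim.

### The ω-categorical case

By Saracino's theorem [16], $\mathbf F$ has an ω-categorical model companion. Its countable model $\mathbf N$ is bi-embeddable with $\mathbf F$, so it has the same big Ramsey degrees. All self-embeddings of $\mathbf N$ are elementary.

Expand $\mathbf N$ by all definable relations. The result $\mathbf N'$ is an ω-categorical Fraïssé structure with the same self-embeddings. Each $\mathrm{Emb}(A,\mathbf N)$ is a finite disjoint union of sets $\mathrm{Emb}(A_i,\mathbf N')$. Hence $\mathbf N'$ has finite degrees, and it admits a big Ramsey structure $\mathbf N^*$.

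On $\mathrm{Emb}(A,\mathbf N)$, the structure $\mathbf N^*$ induces $\sum_i\mathrm{BRD}(A_i)$ colours, all occurring in every copy. This sum is also an upper bound for $\mathrm{BRD}(A)$. So $\mathbf N^*$ is a big Ramsey structure for $\mathbf N$.

Finally, pull $\mathbf N^*$ back along an embedding $\mathbf F\to\mathbf N$. Every copy of $\mathbf F$ contains a copy of $\mathbf N$, so it still contains all colours. ∎

## 7. Proof of Theorem C

Let $M=\widehat G$ be the pointwise closure of $G$.

**Step 1: $M^2$ satisfies (F).** Given $\delta>0$, choose $n$ with $2^{-n}\operatorname{diam}X\le\delta$. The equivariant map $\pi:M^2\to X^{2n}$ that evaluates both coordinates at $x_1,\dots,x_n$ satisfies $d(w,w')\le d(\pi w,\pi w')+\delta$.

Given a colouring $f$ of $M^2$, partition $M^2$ into finitely many nonempty sets $P_k$ with $\operatorname{diam}f(P_k)\le\delta$. Define a colouring of $X^{2n}$ by $g(a)=(d(a,\pi P_k))_k$.

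If $w\in P_k$ and $d(g\pi w,g\pi w')\le\delta$, then $d(w',P_k)\le2\delta$, and so $d(fw,fw')\le3\delta$. Thus $\mathrm{pk}_{3\delta}f(\eta M^2)\le\mathrm{pk}_\delta g(\eta X^{2n})$ for all $\eta$, and (F) follows.

Let $\chi:M\to K$ satisfy (R). Let $Z$ be the pointwise closure of $\{\chi\eta:\eta\in M\}$ in the space of colourings $M\to K$. With the action $(f\eta)(\xi)=f(\eta\xi)$, this is a metrizable $G$-flow. By (R), $\chi$ is a completion point of $Z$.

**Step 2: one net works for all functions.** We find a net $(q_i)$ in $M$ such that $\chi q_i\to\chi$ uniformly and, for every bounded uniformly continuous $\psi:M\to\mathbb R$,
$$\psi q_i\to\psi^*\chi\ \text{ uniformly, for some }\psi^*\in C(K).\tag{4}$$

Index by pairs $i=(S,\varepsilon)$, where $S$ is a finite set of real 1-Lipschitz functions on $M$. Applying (R) to their joint colouring, with $p=1$, gives $q_i$ and 1-Lipschitz maps $\varphi_{i,\psi}:K\to[-\|\psi\|,\|\psi\|]$ for $\psi\in S$.

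By the Arzelà–Ascoli and Tychonoff theorems, we may pass to a subnet along which $\varphi_{i,\psi}$ converges uniformly for every $\psi$. This gives (4) for 1-Lipschitz functions. The functions satisfying (4) form a uniformly closed linear space, since $\|\psi^*\|\le\|\psi\|$. Lipschitz functions are dense among the bounded uniformly continuous ones, so (4) holds in general.

**Step 3: universality.** Let $Y$ be a flow and $y\in Y$. For $h\in C(Y)$, the function $\psi_h(\xi)=h(y\xi)$ is uniformly continuous on $M$. The map $h\mapsto\psi_h^*$ is a unital algebra homomorphism $C(Y)\to C(K)$. So there is a continuous $\pi_y:K\to Y$ such that, for every $h$,
$$h(yq_i\xi)\to h(\pi_y\chi(\xi))\quad\text{uniformly in }\xi.\tag{5}$$
In particular, $y^*=\lim yq_i$ exists, and $\pi_y\chi(\xi)=y^*\xi$.

Apply this first to $Y=Z$ and $y=\chi$. Then $y^*=\chi$, so $\pi_\chi$ sends the colour $\chi(\xi)$ to the colouring $\chi\xi$. Evaluation at $1$ does the reverse. By density, these maps are mutually inverse homeomorphisms. We identify $Z$ with $K$, so that the action satisfies $\chi(\xi)\cdot\eta=\chi(\xi\eta)$. Every $\pi_y$ is then equivariant.

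Now let $y$ be a completion point of $Y$. Suppose that $h\in C(Y)$ vanishes on $\pi_y(K)$. Each set $yq_iM$ is dense, so (5) gives
$$\|h\|=\sup_\xi|h(yq_i\xi)|\to0.$$
Hence $\pi_y$ is onto, and $K$ is a universal completion flow.

**Step 4: uniqueness.** Let $\sigma:K\to K$ be continuous and equivariant. Let $f\in Z$ correspond to $\sigma(\chi(1))$. Then $\sigma\chi(\xi)=f(\xi)$, so $\sigma\chi$ is a colouring.

By (R), there are a 1-Lipschitz $\varphi$ and elements $q_n$ with $\chi q_n\to\chi$ and $\sigma\chi q_n\to\varphi\chi$. Hence $\sigma=\varphi$. If $\sigma$ is onto, it is injective by Fact 1.

For any other universal completion flow $Y$ there are equivariant surjections $K\to Y\to K$. Their composite is injective, so $Y\cong K$.

**Step 5: the Urysohn sphere $\mathbb S$.** Property (F) for $\mathbb S^n$ follows from the theorem announced in [4, §4]. We derive it instead from [1, Corollary 1(ii)]: the countable universal homogeneous metric space $U_m$ with nonzero distances $1/m,2/m,\dots,1$ has finite big Ramsey degrees. The approximation argument is that of Lopez-Abad and Nguyen Van Thé [13].

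Let $(a_i)_{i\ge0}$ be a dense sequence of distinct points of $\mathbb S$. Then $d_m=\lceil md\rceil/m$ is a metric on it. Let $T$ be the tree of sequences $s=(u_0,\dots,u_i)$ in $U_m$ with $d(u_j,u_k)=d_m(a_j,a_k)$ for all $j,k\le i$. Put $a(s)=a_i$ and $u(s)=u_i$.

Form a weighted graph on $U_m\sqcup T$ with three kinds of edges:

- two points of $U_m$ are joined with weight equal to their distance;
- comparable $s,t\in T$ are joined with weight $d(a(s),a(t))$;
- each $s$ is joined to $u(s)$ with weight $2/m$.

A path from $s$ to $t$ inside $T$ has weight at least $d(a(s),a(t))$. Its shortest node $v$ is an initial segment of all its nodes. So its weight is also at least
$$d(a(s),a(v))+d(a(v),a(t))\ge d(u(s),u(t))-2/m.$$
A path meeting $U_m$ has at least as many edges of the third kind as maximal pieces inside $T$. These edges make up for the losses of $2/m$. It follows that the path metric retains the given distances on $U_m$ and between comparable nodes. Truncate it at $1$ and embed the resulting space in $\mathbb S$.

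Every copy $U'\subseteq U_m$ of $U_m$ contains a copy of $(\{a_i\},d_m)$, which gives a branch of $T$. The closure of this branch is a copy $\eta\mathbb S$ of $\mathbb S$, all of whose points are at distance at most $2/m$ from $U'$. By ultrahomogeneity, $\eta\in M$.

Given a colouring $f:\mathbb S^n\to L$, partition $L$ into finitely many pieces of diameter at most $1/m$. There are finitely many isometry types in $U_m^n$. So for some $U'$, the set $f((U')^n)$ meets at most $t$ pieces, where $t$ depends only on $m$ and $n$. Then $\mathrm{pk}_{5/m}f(\eta\mathbb S^n)\le t$. This is (F). ∎

## 8. Proof of Theorem D

Let $V$ be the space of finitely supported sequences over $\mathbb F_2$. The left completion of $G=\mathrm{GL}(V)$ consists of the linear injections $V\to V$. They act by pullback on the compact space of relations on $V$ of given arities.

Call a finite family $x$ of relations *age-persistent* if each of its finite-dimensional restrictions embeds linearly into its restriction to every infinite-dimensional subspace. This says exactly that $x$ is a completion point of its orbit closure.

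For nonzero $u,v$, write $u<v$ if $\max\operatorname{supp}u<\min\operatorname{supp}v$. A *block sequence* is a $<$-increasing sequence. Every infinite-dimensional subspace contains an infinite one.

We use the Milliken–Taylor theorem [15, 17]. It states that for every finite colouring of the block sequences of length $m$, there is an infinite block sequence such that all block sequences of length $m$ in its span have the same colour.

### The first flow

Let $x_0$ consist of $<$ and the two preorders on $V\setminus\{0\}$ that compare minima and maxima of supports. A linear map sending the unit basis to a block sequence preserves and reflects all three relations. So $x_0$ is age-persistent. Let $\mathcal X$ be its orbit closure.

**Lemma 5.** *For every completion point $x\in\mathcal X$ there is an infinite independent sequence $(b_n)$ on whose span $<_x$ is the block order of the basis $(b_n)$, or its reverse.*

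*Proof.* Each finite-dimensional restriction of $x$ can be represented inside $(V,x_0)$.

Choose nonzero vectors $b_n$ that are pairwise inequivalent in both preorders. To do so, given $n$ of them, represent a subspace of dimension greater than $2n$ that contains them. Then pick a nonzero vector in it that vanishes at the endpoints of their supports.

In any representation, endpoints cannot cancel at either end of a sum of distinct $b_n$. So the $b_n$ are independent, and for nonempty finite $I,J$,
$$\sum_{i\in I}b_i<_x\sum_{j\in J}b_j\iff b_i<_xb_j\text{ for all }i\in I,\ j\in J.$$
By Ramsey's theorem, we may assume that $(b_n)$ is $<_x$-increasing, is $<_x$-decreasing, or has no related pair. In the last case $<_x$ is empty on the span, which is impossible for a completion point. ∎

### The second flow

A set of triples is *sum-free* if it contains no $p,q,r$ with $p+q+r=0$.

**Lemma 6.** *There is a nonempty, sum-free, age-persistent relation $R\subseteq V^3$.*

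We plant every finite sum-free configuration in every infinite-dimensional subspace. In each planted copy, the length of a tail encodes the initial part, as in Maurey–Rosenthal coding [14].

*Proof.* Enumerate as $(E_n,C_n)$ all pairs in which $E_n=\mathbb F_2^k$ for some $k\ge3$, and $C_n$ is a sum-free set of linearly independent triples from $E_n$.

**Traces.** The *trace* $\operatorname{tr}(u)$ of a word over $\mathbb F_2^3$ is obtained by deleting zeros and then collapsing each run of equal letters to one letter. The trace of a prefix is a prefix of the trace. We regard a triple in $V^3$ as the word of its columns.

For $a\in E_n^3$ and $\xi\in E_n^*$, put $a[\xi]=(\xi(a_1),\xi(a_2),\xi(a_3))$. Extend this notation to words letter by letter. The triple $a$ is independent exactly when $\xi\mapsto a[\xi]$ is onto.

We construct words $w_n$ over $E_n^*\setminus\{0\}$, of length at least $n$ and with letters spanning $E_n^*$, such that:

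> **(P)** If $a\in E_n^3$ is independent, $b\in E_m^3$, and $\operatorname{tr}a[w_n]$ is a prefix of $\operatorname{tr}b[w_m]$, then $n=m$ and $a=b$.

The hypothesis of (P) forces $b$ to be independent as well.

Let $\xi_1,\dots,\xi_k$ be a basis of $E_n^*$. Begin $w_n$ with
$$(\xi_1\xi_2)^N(\xi_1\xi_2\xi_3)^N\cdots(\xi_1\cdots\xi_k)^N.$$
For independent $a$, there is $j$ such that $a[\xi_1],\dots,a[\xi_j]$ span a plane. Hence the longest prefix of $\operatorname{tr}a[w_n]$ that does not span $\mathbb F_2^3$ has length in $[N,k^2N]$. Choose $N\ge n$ so that these intervals are disjoint for different $n$. This ensures $n=m$ in (P).

Next, treat in turn each pair of distinct independent triples $a,b\in E_n^3$. Choose $\xi$ with $a[\xi]\ne b[\xi]$. By symmetry we may assume $a[\xi]\ne0$. Let the word $v$ list all nonzero $\zeta$ with $b[\zeta]\ne a[\xi]$.

Together with $0$, these $\zeta$ make up seven eighths of $E_n^*$. So both $a[v]$ and $b[v]$ contain at least two distinct nonzero letters. The letter $a[\xi]$ occurs in $a[v]$ but not in $b[v]$.

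If $w$ is the word built so far, the traces of $a[wvv\cdots]$ and $b[wvv\cdots]$ are therefore infinite and different. Append enough copies of $v$ that the two traces differ at some position. Later extensions preserve this difference. This proves (P).

**Frames.** A *realization* of a word $\zeta_1\cdots\zeta_l$ over $E_n^*$ is a linear map $e\mapsto\sum_i\zeta_i(e)c_i$, where $c_1<\dots<c_l$ in $V$. If $\beta$ realizes $w$, then $\operatorname{tr}\beta(a)=\operatorname{tr}a[w]$.

A *head* is a pair $(n,\beta)$ in which $\beta$ realizes $w_n$. Its *end* is the last coordinate used by $\beta$. Only finitely many heads have a given end. So we can enumerate the heads as $(n_j,\beta_j)$ with nondecreasing ends. Choose positive integers $T_j$ recursively so that
$$T_j>2\ell_i\ \text{ for all }i<j,\qquad\text{where }\ell_i=(T_i+1)\,|w_{n_i}|.$$

A *frame of level $j$* is a map $\alpha=\beta_j+\tau$, where $\tau$ realizes $w_{n_j}^{T_j}$ using only coordinates beyond the end of $\beta_j$. Frames are injective. Let $R$ be the union of the sets $\alpha(C_{n_j})$ over all $j$ and all frames $\alpha$ of level $j$.

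**$R$ is sum-free.** Suppose $p+q+r=0$, where $p=\alpha(a)$, $q=\alpha'(a')$ and $r=\alpha''(a'')$ are members of $R$ coming from frames of levels $j\ge j'\ge j''$.

The traces of $q$ and $r$ have lengths at most $\ell_{j'}$ and $\ell_{j''}$. So fewer than $\ell_{j'}+\ell_{j''}$ cuts divide $\mathbb N$ into intervals on which $q$ and $r$ each have at most one nonzero column value. On each such interval, the columns of $p=q+r$ span at most a plane.

But there are $T_j$ disjoint intervals on each of which the columns of $p$ span $\mathbb F_2^3$. Each of them must contain a cut. Thus $T_j<\ell_{j'}+\ell_{j''}$, which forces $j=j'$.

Consequently $r$ agrees with $\beta_j(a+a')$ up to the end of $\beta_j$. The end of $\beta_{j''}$ comes no later, so $\operatorname{tr}a''[w_{n_{j''}}]$ is a prefix of $\operatorname{tr}(a+a')[w_{n_j}]$. By (P), $n_{j''}=n_j$ and $a''=a+a'$. This contradicts the sum-freeness of $C_{n_j}$.

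**$R$ is age-persistent.** Let $\alpha$ be a frame whose head has index $n$. Suppose $\alpha(b)\in R$, say $\alpha(b)=\alpha'(a)$, where the head of $\alpha'$ has index $m$ and $a\in C_m$. Then $b$ is independent, and $\operatorname{tr}b[w_n]$ and $\operatorname{tr}a[w_m]$ are prefixes of the same word. By (P), $m=n$ and $b=a$. Hence $\alpha^{-1}(R)=C_n$.

For every $n$, each infinite-dimensional subspace contains the range of such a frame. Since $R$ is a sum-free set of independent triples, each of its restrictions to a subspace of finite dimension at least $3$ is isomorphic to some $(E_n,C_n)$. So $R$ is age-persistent. It is nonempty because some $C_n$ is. ∎

Let $\mathcal Y$ be the orbit closure of $R$. All its points are sum-free relations.

### No completion flow maps onto both

Suppose that a completion flow maps onto both $\mathcal X$ and $\mathcal Y$. Let $x$ and $y$ be the images of one of its completion points. They are completion points of $\mathcal X$ and $\mathcal Y$, and the pair $(x,y)$ is age-persistent.

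Take $(b_n)_{n\ge1}$ from Lemma 5. From now on, block sequences are taken with respect to this basis. Since $y$ is a completion point of $\mathcal Y$, it contains a triple from the span of $(b_n)$. Write this triple as $P(b_1,\dots,b_m)$, where $P$ is a triple of linear forms.

By the Milliken–Taylor theorem, there is an infinite block sequence $(c_n)$ such that the truth value of
$$P(d_1,\dots,d_m)\in y$$
is the same for all block sequences $(d_1,\dots,d_m)$ in its span.

By age-persistence, the restriction of $(x,y)$ to the span of $b_1,\dots,b_m$ embeds into the span of $(c_n)$. The embedding preserves $<_x$, so by Lemma 5 it sends $(b_1,\dots,b_m)$ to a block sequence. It also preserves $y$. The common truth value is therefore "true".

Thus $y$ contains the three triples
$$P(c_1,c_3,\dots,c_{2m-1}),\qquad P(c_2,c_4,\dots,c_{2m}),\qquad P(c_1+c_2,\dots,c_{2m-1}+c_{2m}).$$
Their sum is zero, although $y$ is sum-free. This contradiction proves Theorem D. ∎

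There is no conflict with Theorem C. The trace length of an independent triple takes every value at least $3$ in every infinite-dimensional subspace, so $V$ does not have finite big Ramsey degrees.

## References

1. M. Balko, D. Chodounský, J. Hubička, M. Konečný, J. Nešetřil, L. Vena, *Big Ramsey degrees and forbidden cycles*, EuroComb 2021; arXiv:2105.12184.
2. M. Balko, D. Chodounský, N. Dobrinen, J. Hubička, M. Konečný, L. Vena, A. Zucker, *Exact big Ramsey degrees for finitely constrained binary free amalgamation classes*, J. Eur. Math. Soc. 28 (2026).
3. D. Bartošová et al., *Oscillating subalgebras of the atomless countable Boolean algebra*, arXiv:2505.22603.
4. T. Bice, N. de Rancourt, J. Hubička, M. Konečný, *Big Ramsey degrees in the metric setting*, EuroComb 2023; arXiv:2303.14577.
5. D. Burago, Yu. Burago, S. Ivanov, *A Course in Metric Geometry*, AMS, 2001.
6. D. Devlin, *Some partition theorems and ultrafilters on ω*, PhD thesis, Dartmouth College, 1979.
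7. M. Gromov, *Groups of polynomial growth and expanding maps*, Publ. Math. IHÉS 53 (1981).
8. Y. Hu, *Big Ramsey degrees and structures in relational languages*, arXiv:2610.25715.
9. J. Hubička, M. Konečný, S. Todorcevic, A. Zucker, *On big Ramsey degrees of universal ω-edge-labeled hypergraphs*, 2025.
10. J. Hubička, A. Zucker, *A survey on big Ramsey structures*, arXiv:2407.17958.
11. A. Kechris, V. Pestov, S. Todorcevic, *Fraïssé limits, Ramsey theory, and topological dynamics of automorphism groups*, Geom. Funct. Anal. 15 (2005).
12. C. Laflamme, N. Sauer, V. Vuksanovic, *Canonical partitions of universal structures*, Combinatorica 26 (2006).
13. J. Lopez-Abad, L. Nguyen Van Thé, *The oscillation stability problem for the Urysohn sphere: a combinatorial approach*, Topology Appl. 155 (2008).
14. B. Maurey, H. Rosenthal, *Normalized weakly null sequence with no unconditional subsequence*, Studia Math. 61 (1977).
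15. K. Milliken, *Ramsey's theorem with sums or unions*, J. Combin. Theory Ser. A 18 (1975).
16. D. Saracino, *Model companions for ℵ₀-categorical theories*, Proc. Amer. Math. Soc. 39 (1973).
17. A. Taylor, *A canonical partition relation for finite subsets of ω*, J. Combin. Theory Ser. A 21 (1976).
18. A. Zucker, *Big Ramsey degrees and topological dynamics*, Groups Geom. Dyn. 13 (2019), 235–276.
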